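\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hdim}{hdim}
\newcommand{\FF}{\mathbb F}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\begin{document}
\title{Laws and free subgroups in groups of positive Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A profinite group is \emph{randomly free} if, for every $k$, almost every $k$-tuple of its elements is a basis of a free subgroup. We prove that a closed group of automorphisms of a spherically homogeneous rooted tree is randomly free as soon as its Hausdorff dimension is positive. In particular it satisfies no law, which settles a problem of Ab\'ert and Vir\'ag. The same method shows that pro-$p$ groups of positive rank gradient are randomly free, as asked by Kionke, Otmen, Toti, Vannacci and Weigel.
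\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a profinite group and let $w$ be a nontrivial word in $k$ variables. Write $P(G,w)$ for the Haar measure of the set of $k$-tuples on which $w$ vanishes. In the terminology of Larsen and Shalev \cite{LS16,LS18}, $w$ is a \emph{probabilistic identity} of $G$ if $P(G,w)>0$, and $G$ is \emph{randomly free} if it has no probabilistic identity. Equivalently, for every $k$, almost every $k$-tuple freely generates an abstract free group. A randomly free group satisfies no law. Shalev \cite{shalev} conjectured the converse for finitely generated pro-$p$ groups. Examples of randomly free groups include closed weakly branch groups \cite{abert}, groups with infinitely many pairwise non-isomorphic nonabelian upper composition factors \cite{LS18}, and compact analytic groups over a non-archimedean local field which are not virtually soluble \cite{kotvw}.

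\medskip

Let $T$ be a spherically homogeneous rooted tree with levels $L_0,L_1,\dots$, so that each vertex of $L_{n-1}$ has the same finite number $m_n\geq 2$ of children. Put $A=\Aut T$ and, for $G\leq A$, let $G_n$ be the pointwise stabilizer of $L_n$ in $G$. The Hausdorff dimension of a closed subgroup $G$ is given by
\begin{equation}\label{dim}
\hdim G=\liminf_{n\to\infty}\frac{\log|G:G_n|}{\log|A:A_n|}
\end{equation}
(see \cite{BS}). Ab\'ert and Vir\'ag \cite{AV} developed a dimension theory for the subgroups of the Sylow pro-$p$ subgroup of the automorphism group of the $p$-ary tree. They measured dimension relative to that Sylow subgroup, which multiplies \eqref{dim} by a constant. They proved that soluble subgroups have dimension zero and that closed subgroups of dimension one contain nonabelian free subgroups. What happens in between has been a problem since their paper. Can a group of positive dimension satisfy a law? Must it contain a nonabelian free subgroup, if it is closed? Fari\~na-Asategui \cite{FA} proved that self-similar groups of positive dimension satisfy no law. He also showed that groups of positive dimension need not be weakly branch, so the theorem of \cite{abert} on those groups does not cover them.

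We answer both questions, without assuming self-similarity, transitivity, finite generation or a bound on the degrees.

\begin{thm}\label{main}
A closed subgroup of $\Aut T$ of positive Hausdorff dimension is randomly free. In particular it satisfies no law and it has a dense free subgroup.
\end{thm}

The proof works equally well with the upper limit in \eqref{dim}. It rests on an estimate for finite permutation groups (Theorem \ref{tower}). Suppose that $J$ steps in a tower of transitive actions have a kernel whose base size is at least a fixed proportion of the degree. Then a given word fixes a given point with probability at most $2^{-J}$ times a polynomial in $J$.

The method has a parallel in the work of Detomi and Lucchini \cite{DL} on invariable generation. An element $x$ of a finite group $Q$ fixes a subspace of dimension only $|Q|/|x|$ in the regular module. From this count they deduce that a layer as large as the regular module forces a definite increase in the number of invariable generators, provided the elements below it have large order, and they iterate along a tower of wreath products. We make a similar count for words. The equation $xv=v$ expresses each coordinate of $v$ in terms of one other coordinate. A word of length $\ell$ that holds too often expresses each coordinate of a layer in terms of $\ell-1$ others. If the shorter words are well spread, it does so in many disjoint ways, and then the layer must be small. Thus each large layer halves the probability, up to an error coming from shorter words.

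\medskip

The estimate gives more than the vanishing of the dimension. Define the \emph{density} of $G$ at level $n$ by
$$\gamma_n(G)=\frac{\log|G_{n-1}:G_n|}{\log|A_{n-1}:A_n|}.$$
For soluble groups, the sum of the densities is bounded in \cite{AV} in terms of the derived length. We obtain a bound for every law, and indeed for every probabilistic identity. It does not depend on the tree.

\begin{thm}\label{sum}
Let $G$ be a closed subgroup of $\Aut T$ with a probabilistic identity $w$ of length $\ell$. Then
$$\sum_{n\geq 1}\gamma_n(G)\leq 22\,\ell^2+4\log_2\frac1{P(G,w)}.$$
\end{thm}

Summability is the most that can be said about the decay of the densities, even for abelian groups (see the end of Section \ref{s:sum}).

Another measure of the size of a finitely generated profinite group $G$ is its \emph{rank gradient}. This is the infimum of $(d(U)-1)/|G:U|$ over the open subgroups $U$, where $d(U)$ is the least number of topological generators of $U$. Nikolov \cite{nikolov} proved that a pro-$p$ group of positive rank gradient satisfies no identity on cosets of an open subgroup. Kionke, Otmen, Toti, Vannacci and Weigel \cite{kotvw} proved that a pro-$p$ group is randomly free if an open subgroup maps onto a nonabelian free pro-$p$ group, and asked whether positive rank gradient is enough. It is. Write $d_p(N)$ for the dimension of the largest elementary abelian $p$-quotient of a profinite group $N$.

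\begin{thm}\label{gradient}
Let $G$ be an infinite finitely generated profinite group with a probabilistic identity, and let $N_1\geq N_2\geq\cdots$ be open normal subgroups with trivial intersection. Then $d_p(N_n)/|G:N_n|\to 0$ for every prime $p$. In particular, a finitely generated pro-$p$ group of positive rank gradient is randomly free.
\end{thm}

Theorems \ref{main} and \ref{gradient} confirm Shalev's conjecture for the pro-$p$ groups to which they apply, but we do not prove that conjecture in general. Also, the free subgroups in Theorem \ref{main} are abstract free groups. We do not decide whether a pro-$p$ group of positive dimension must contain a nonabelian free pro-$p$ subgroup.

\section{Preliminaries}

Actions of profinite groups on finite sets are continuous and are written on the right. We fix $k\geq1$, we take words to be reduced words in $x_1,\dots,x_k$, and we write $\mu$ for the normalized Haar measure on $G^k$. This measure is invariant under translating, inverting or permuting the coordinates, and under simultaneous conjugation. If $\Omega$ is a finite transitive $G$-set and $w$ is a word, put
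$$\theta_\Omega(w)=\max_{\omega,\eta\in\Omega}\ \mu\{g\in G^k\mid \omega\, w(g)=\eta\}.$$
Then $P(G,w)\leq\theta_\Omega(w)$. Moreover $\theta_\Omega(w)\leq\theta_{\overline\Omega}(w)$ whenever there is a map of transitive $G$-sets $\Omega\to\overline\Omega$.

Let $w$ have length $\ell\geq1$. Permuting and inverting variables does not change the distribution of $w(g)$, so we may always suppose that the last letter of $w$ is $x_1$. For $0\leq i\leq \ell-1$ let $u_i$ be the prefix of $w$ of length $i$, and put
\begin{equation}\label{si}
s_i=u_{\ell-1}^{-1}u_i\qquad(0\leq i\leq \ell-2).
\end{equation}
Each $s_i$ is a nontrivial word of length less than $\ell$. Since $w$ is reduced, its penultimate letter is not $x_1^{-1}$.

Let a group $K$ act on a finite set $\Omega$. A subset $S$ \emph{determines} a point $\alpha$ if the pointwise stabilizer of $S$ in $K$ fixes $\alpha$. A \emph{base} is a subset which determines every point, and $b(K,\Omega)$ is the least size of a base. A base for $K$ is also a base for every subgroup of $K$.

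The count mentioned in the introduction is the following \cite[Lemma 9]{DL}. It holds over any field, because the sums of the cosets of $\langle x\rangle$ form a basis of the fixed space.

\begin{lemma}\label{fixed}
Let $Q$ be a finite group, $\FF$ a field and $x\in Q$. The subspace of $\FF Q$ fixed by multiplication by $x$ has dimension $|Q|/|x|$.
\end{lemma}

To treat relations with more than two terms we use the next two lemmas. The second is the random sampling argument which Katz and Trevisan \cite{KT} used to bound the rate of locally decodable codes.

\begin{lemma}\label{greedy}
Let $(Y,\mu)$ be a probability space, $\Omega$ a finite set and $\alpha\in\Omega$. Let $\sigma_0,\dots,\sigma_{\ell-2}\colon Y\to\Omega$ be measurable maps whose fibres all have measure at most $\theta$, and put $S(y)=\{\sigma_0(y),\dots,\sigma_{\ell-2}(y)\}$. If $D\subseteq Y$ and $\mu(D)>r\ell^2\theta$, then there are $y_1,\dots,y_r\in D$ such that the sets $S(y_j)$ are pairwise disjoint and do not contain $\alpha$.
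\end{lemma}

\begin{proof}
Suppose $y_1,\dots,y_{j-1}$ have been chosen, where $j\leq r$. The set $X=\{\alpha\}\cup S(y_1)\cup\dots\cup S(y_{j-1})$ has at most $r\ell$ points. Hence the elements $y$ for which $S(y)$ meets $X$ form a set of measure at most $r\ell^2\theta$, and we choose $y_j\in D$ outside this set.
\end{proof}

\begin{lemma}\label{sample}
Let $\Omega$ be a nonempty finite set, let $0<\delta\leq1/2$, and let $\ell$ and $r$ be positive integers with $r\geq\delta^{-\ell}$. Suppose that to each $\alpha\in\Omega$ are attached $r$ pairwise disjoint subsets $S_1(\alpha),\dots,S_r(\alpha)$ of size at most $\ell-1$. Then there is $\Delta\subseteq\Omega$ with $|\Delta|<2\delta|\Omega|$ such that, for every $\alpha\notin\Delta$, some $S_j(\alpha)$ is contained in $\Delta$.
\end{lemma}

\begin{proof}
Form a random set $X$ by taking each point independently with probability $\delta$. Let $X'$ consist of the points $\alpha$ for which no $S_j(\alpha)$ lies in $X$. By disjointness, the probability that $\alpha\in X'$ is at most
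$$(1-\delta^{\ell-1})^r\leq \exp(-r\delta^{\ell-1})\leq \exp(-1/\delta)<\delta.$$
So the expected size of $X\cup X'$ is less than $2\delta|\Omega|$, and some outcome gives the required set $\Delta=X\cup X'$.
\end{proof}

In the proof of Theorem \ref{gradient}, and only there, we also use the solution of the restricted Burnside problem, completed by Zelmanov \cite{Z1,Z2}.

\begin{thm}\label{rbp}
The order of a finite $d$-generated group of exponent $e$ is bounded in terms of $d$ and $e$.
\end{thm}

\section{Proof of Theorem \ref{main}}

We first measure the effect of a single large layer. The device of changing only the last step in the trajectory of a point is taken from Ab\'ert \cite{abert}. His hypothesis guarantees that this change can always be made. We will show instead that the tuples for which it cannot be made are rare.

\begin{prop}\label{step}
Let $G$ be a profinite group and $\Omega\to\overline\Omega$ a map of finite transitive $G$-sets. Let $K$ be the kernel of the action on $\overline\Omega$, and assume that $b(K,\Omega)\geq c|\Omega|$, where $0<c\leq1$. Let $w$ be a word of length $\ell\geq1$, and let $\theta$ be the maximum of $\theta_\Omega(u)$ over the nontrivial words $u$ of length less than $\ell$, with $\theta=0$ if $\ell=1$. Then
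$$\theta_\Omega(w)\leq\frac12\,\theta_{\overline\Omega}(w)+\ell^2\left(\frac2c\right)^{\ell}\theta.$$
\end{prop}

\begin{proof}
We suppose that $w$ ends in $x_1$ and use the notation of \eqref{si}. The word ``determines'' refers to the action of $K$ on $\Omega$. For $\alpha\in\Omega$ and $g\in G^k$ put
$$S(\alpha,g)=\{\alpha\, s_i(g)\mid 0\leq i\leq\ell-2\},\qquad
D(\alpha)=\{g\in G^k\mid S(\alpha,g)\text{ determines }\alpha\}.$$
If $h\in G$ then $S(\alpha h,g^h)=S(\alpha,g)h$. As $K$ is normal, it follows that $D(\alpha h)=D(\alpha)^h$. Hence $\pi=\mu(D(\alpha))$ does not depend on $\alpha$.

Let $\delta=c/2$ and $r=\lceil\delta^{-\ell}\rceil$. If $\pi>r\ell^2\theta$, then by Lemma \ref{greedy} every $\alpha$ is determined by each of $r$ pairwise disjoint sets of size at most $\ell-1$. The set $\Delta$ given by Lemma \ref{sample} is then a base for $K$ with fewer than $c|\Omega|$ points, contrary to our assumption. Since $r\leq 2\delta^{-\ell}$, we conclude that
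\begin{equation}\label{pi}
\pi\leq 2\ell^2(2/c)^\ell\,\theta.
\end{equation}

For $\omega\in\Omega$ let $D'(\omega)$ be the set of tuples $g$ such that $g\in D(\omega\,u_{\ell-1}(g))$. In other words, $g\in D'(\omega)$ when the points $\omega\, u_0(g),\dots,\omega\, u_{\ell-2}(g)$ determine $\omega\, u_{\ell-1}(g)$. Again $D'(\omega h)=D'(\omega)^h$, so the measure of $D'(\omega)$ does not depend on $\omega$. For fixed $g$, the map $\omega\mapsto\omega\, u_{\ell-1}(g)$ is a permutation of $\Omega$. Therefore $g$ belongs to as many of the sets $D'(\omega)$ as of the sets $D(\alpha)$. Integrating over $g$ gives
\begin{equation}\label{same}
\mu(D'(\omega))=\pi\qquad\text{for all }\omega\in\Omega.
\end{equation}

Now fix $\omega,\eta\in\Omega$, with images $\overline\omega,\overline\eta\in\overline\Omega$, and consider
$$E=\{g\mid\omega\, w(g)=\eta\}\ \subseteq\ \overline E=\{g\mid\overline\omega\, w(g)=\overline\eta\}.$$
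We claim that
\begin{equation}\label{claim}
\mu(E\setminus D'(\omega))\leq\mu(\overline E\setminus E).
\end{equation}
Call $\tau=(\omega_0,\dots,\omega_{\ell-1})$, where $\omega_i=\omega\, u_i(g)$, the \emph{trajectory} of $g$. Whether $g\in D'(\omega)$ depends only on its trajectory. Partition $E\setminus D'(\omega)$ into sets $E_\tau$ according to the trajectory. For each $\tau$ that occurs, choose $z_\tau\in K$ which fixes $\omega_0,\dots,\omega_{\ell-2}$ and moves $\omega_{\ell-1}$. For $g\in E_\tau$ put
$$g'=(z_\tau g_1,g_2,\dots,g_k).$$

The tuple $g'$ also has trajectory $\tau$. To see this, consider the $i$th letter of $w$, where $1\leq i\leq\ell-1$. If it is not $x_1^{\pm1}$, it has the same value on $g$ and $g'$. If it is $x_1$, then $\omega_{i-1}z_\tau g_1=\omega_{i-1}g_1=\omega_i$. If it is $x_1^{-1}$, then $i\leq\ell-2$ because $w$ is reduced, so $\omega_{i-1}g_1^{-1}z_\tau^{-1}=\omega_iz_\tau^{-1}=\omega_i$. At the last letter, however,
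$$\omega\, w(g')=\omega_{\ell-1}z_\tau g_1\neq\omega_{\ell-1}g_1=\eta.$$
So $g'\notin E$, while $g'\in\overline E$ because $z_\tau$ acts trivially on $\overline\Omega$. The map $g\mapsto g'$ is a translation on each $E_\tau$, and the images of different sets $E_\tau$ are disjoint because trajectories are preserved. This proves \eqref{claim}.

By \eqref{same} and \eqref{claim} we have $\mu(E)-\pi\leq\mu(\overline E)-\mu(E)$. Thus $2\mu(E)\leq\theta_{\overline\Omega}(w)+\pi$, and \eqref{pi} completes the proof.
\end{proof}

\begin{thm}\label{tower}
Let $G$ be a profinite group and let $\Omega_n\to\dots\to\Omega_1\to\Omega_0$ be maps of finite transitive $G$-sets. Let $K_i$ be the kernel of the action on $\Omega_i$, let $0<c\leq1$, and suppose that $b(K_{i-1},\Omega_i)\geq c|\Omega_i|$ for $J$ values of $i\in\{1,\dots,n\}$. Then every word $w$ of length $\ell\geq1$ satisfies
$$\theta_{\Omega_n}(w)\leq 2^{-J}(1+aJ)^{\ell-1},\qquad\text{where } a=\ell^2(2/c)^\ell.$$
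\end{thm}

\begin{proof}
We may assume $J\geq1$. Let $i_1<\dots<i_J$ be the given values of $i$. For $1\leq j\leq J$ and $1\leq m\leq\ell$, let $t_j(m)$ be $2^j$ times the maximum of $\theta_{\Omega_{i_j}}(u)$ over the nontrivial words $u$ of length at most $m$. Put $t_0(m)=1$ and $t_j(0)=0$. Since $\theta_{\Omega_i}(u)$ does not increase with $i$, Proposition \ref{step} gives
$$t_j(m)\leq t_{j-1}(m)+a\,t_j(m-1)\qquad(j,m\geq1).$$
Hence $t_j(m)\leq 1+a\sum_{h=1}^j t_h(m-1)$. We deduce by induction on $m$ that $t_j(m)\leq(1+aj)^{m-1}$. This is clear for $m=1$, and for $m\geq2$ we get
$$t_j(m)\leq 1+aj(1+aj)^{m-2}\leq(1+aj)^{m-1}.$$
Finally $\theta_{\Omega_n}(w)\leq 2^{-J}t_J(\ell)$.
\end{proof}

Now let $G$ be a closed subgroup of $A=\Aut T$. If $n\geq1$ and $v\in L_n$ has $G$-orbit $O$, put
$$\beta(v)=\frac{b(G_{n-1},O)}{|O|}\in[0,1].$$
By a \emph{path} we mean a sequence $v_0,\dots,v_n$ in which $v_0$ is the root and $v_i$ is a child of $v_{i-1}$. If a path of length $n$ is chosen uniformly at random, each $v_i$ is uniformly distributed in $L_i$.

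\begin{cor}\label{path}
Let $v_0,\dots,v_n$ be a path and let $J$ be the number of $i\geq1$ with $\beta(v_i)\geq c$, where $0<c\leq 1$. With $w$, $\ell$ and $a$ as in Theorem \ref{tower}, we have $P(G,w)\leq2^{-J}(1+aJ)^{\ell-1}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{tower} to the orbits $\Omega_i=v_iG$. The kernel $K_{i-1}$ contains $G_{i-1}$, so $b(K_{i-1},\Omega_i)\geq\beta(v_i)|\Omega_i|$.
\end{proof}

\begin{lemma}\label{density}
For every $n\geq1$ we have $\gamma_n(G)\leq \frac{2}{|L_n|}\sum_{v\in L_n}\beta(v)$.
\end{lemma}

\begin{proof}
Choose a base of least size for $G_{n-1}$ on each $G$-orbit in $L_n$. The union of these is a base for $G_{n-1}$ on $L_n$, of size $b=\sum_{v\in L_n}\beta(v)$. An element of $G_{n-1}/G_n$ is known from the images of the base points, and each of them has at most $m_n$ possible images. So $|G_{n-1}:G_n|\leq m_n^b$. On the other hand $m!\geq m^{m/2}$ for all $m\geq 1$, whence
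$$|A_{n-1}:A_n|=(m_n!)^{|L_{n-1}|}\geq m_n^{|L_n|/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $P(G,w)>0$ for a nontrivial word $w$, and fix $0<c\leq1$. The bound in Corollary \ref{path} tends to zero as $J\to\infty$. So there is $J_0$ such that every path contains at most $J_0$ vertices $v$ with $\beta(v)\geq c$. Let $\lambda_n$ be the proportion of such vertices in $L_n$. Averaging over paths gives $\sum_n\lambda_n\leq J_0$, and hence $\lambda_n\to0$. By Lemma \ref{density} we have $\gamma_n(G)\leq2(c+\lambda_n)$. As $c$ is arbitrary, $\gamma_n(G)\to0$.

The quotient in \eqref{dim} is the average of $\gamma_1(G),\dots,\gamma_n(G)$ with the weights $\log|A_{i-1}:A_i|$, whose sum diverges. So it tends to zero too. This proves that a closed subgroup of positive dimension is randomly free.

If $G$ is randomly free, then almost every infinite sequence of its elements freely generates a free group, because there are only countably many words. Almost every sequence is also dense, because the topology of $G$ has a countable base. Thus $G$ has a dense free subgroup.
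\end{proof}

If $G$ is moreover a $d$-generated pro-$p$ group, then its Frattini subgroup is open, so $k\geq d$ random elements generate it with positive probability. In that case $G$ has dense free subgroups of every finite rank $k\geq d$.

\section{Proof of Theorem \ref{sum}}\label{s:sum}

We now keep track of the dependence on $c$ in Corollary \ref{path}.

\begin{prop}\label{pathsum}
Let $G$ be a closed subgroup of $\Aut T$, and let $w$ be a word of length $\ell\geq1$ with $\varepsilon=P(G,w)>0$. Then every path $v_0,\dots,v_n$ satisfies
$$\sum_{i=1}^n\beta(v_i)\leq 11\,\ell^2+2\log_2(1/\varepsilon).$$
\end{prop}

\begin{proof}
For $0<c\leq1$ let $J=J(c)$ be the number of $i\geq 1$ with $\beta(v_i)\geq c$, and let $a=\ell^2(2/c)^\ell$. Since $a\geq1$, and $t\leq2^t$ for all real $t$, we have
$$1+aJ\leq a(1+J)\leq 2\ell a\left(1+\frac J{2\ell}\right)\leq 4\ell a\,2^{J/(2\ell)}.$$
Corollary \ref{path} therefore gives $\varepsilon\leq 2^{-J/2}(4\ell a)^\ell$. From $2\ell\leq2^\ell$ we get $4\ell^3\leq2^{3\ell}$, so $\log_2(4\ell a)\leq4\ell+\ell\log_2(1/c)$. Hence
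$$J(c)\leq2\log_2(1/\varepsilon)+8\ell^2+2\ell^2\log_2(1/c).$$
The result follows on integrating, because $\sum_i\beta(v_i)=\int_0^1J(c)\,dc$ and $\int_0^1\log_2(1/c)\,dc=1/\ln 2<3/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
By Lemma \ref{density}, the sum $\gamma_1(G)+\dots+\gamma_n(G)$ is at most twice the average of $\sum_{i=1}^n\beta(v_i)$ over the paths of length $n$. Apply Proposition \ref{pathsum} and let $n\to\infty$.
\end{proof}

No particular rate of decay follows from a law. Let $T$ be the binary tree, and let $a_1,a_2,\dots$ be non-negative integers with $\sum_na_n/2^{n-1}\leq1$. Level by level, we can choose $a_n$ vertices in $L_{n-1}$ so that no chosen vertex is a descendant of another. At each chosen vertex take the involution that exchanges the two subtrees below it. These involutions generate a closed abelian group of exponent at most $2$, whose density at level $n$ is $a_n/2^{n-1}$.

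\section{Proof of Theorem \ref{gradient}}

Let $G$ be a profinite group generated topologically by $d$ elements, and let $N$ be an open normal subgroup. Put $Q=G/N$ and $R=\FF_pQ$. Let $M$ be the largest elementary abelian $p$-quotient of $N$, regarded as a left $R$-module by conjugation, so that $\dim M=d_p(N)$. The following lemma reduces the problem to a count in the regular module. Normalizing derivations along an element of large order is the usual first step in estimates of cost and rank gradient.

\begin{lemma}\label{coh}
Suppose that $h_1,\dots,h_r\in R$ annihilate $M$, and put
$$W=\{v\in R\mid vh_1=\dots=vh_r=0\}.$$
If $Q$ has an element of order $e$, then
$$\dim M\leq d\,\dim W+(r+1)\frac{|Q|}{e}.$$
\end{lemma}

\begin{proof}
Let $G$ act on $R$ by left multiplication. Let $Z$ be the space of continuous derivations $G\to R$, and let $B$ be the subspace of inner derivations. Both are right $R$-modules. Since $H^1(Q,R)=H^2(Q,R)=0$, the inflation--restriction sequence shows that restriction to $N$ gives an isomorphism of right $R$-modules
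$$Z/B\cong\Hom_R(M,R).$$
Let $t\colon R\to\FF_p$ be the coefficient of the identity. The bilinear form $t(vv')$ is symmetric and nondegenerate. Composition with $t$ identifies $\Hom_R(M,R)$ with the dual space of $M$, so $\dim Z/B=\dim M$. If $\phi\in\Hom_R(M,R)$, $m\in M$ and $v\in R$, then
$$t(\phi(m)h_jv)=t(h_jv\,\phi(m))=t(\phi(h_jvm))=0.$$
Hence $\phi(m)h_j=0$. This shows that $Zh_j\subseteq B$ for every $j$.

Choose $x\in G$ of order $e$ modulo $N$, and let $Z_0$ be the right submodule of derivations vanishing at $x$. By Lemma \ref{fixed}, the kernel and the cokernel of left multiplication by $x-1$ on $R$ have dimension $|Q|/e$. Evaluation at $x$ gives a map $Z\to R/(x-1)R$ with kernel $Z_0+B$. The elements of $Z_0\cap B$ are the inner derivations defined by vectors fixed by $x$. Therefore
$$\dim M\leq\dim Z_0+\frac{|Q|}e\qquad\text{and}\qquad\dim(Z_0\cap B)\leq\frac{|Q|}e.$$
Right multiplication by $h_j$ maps $Z_0$ into $Z_0\cap B$. So the subspace $Z_1$ of $Z_0$ annihilated by all the $h_j$ has codimension at most $r|Q|/e$. A derivation in $Z_1$ takes its values in $W$, and it is known from its values on $d$ generators of $G$. Thus $\dim Z_1\leq d\,\dim W$, and the lemma follows.
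\end{proof}

\begin{proof}[Proof of Theorem \ref{gradient}]
Let $d=d(G)$. Choose a nontrivial word $w$, of least possible length $\ell$, such that some fibre $E=\{g\in G^k\mid w(g)=a\}$ with $a\in G$ has positive measure. Such a word exists by hypothesis, and $\ell\geq2$ because $G$ is infinite. We suppose that $w$ ends in $x_1$ and use the notation of \eqref{si}.

If $u$ is a nontrivial word shorter than $w$, then
\begin{equation}\label{spread}
\theta_{G/N_n}(u)\to0\qquad\text{as }n\to\infty.
\end{equation}
Indeed, the sequence is non-increasing. Suppose that it is bounded below by $\theta>0$. The cosets of $N_n$ which contain $u(g)$ with probability at least $\theta$ then form an inverse system of nonempty finite sets. A point of the inverse limit is an element of $G$ whose fibre under $u$ has measure at least $\theta$, and this contradicts the choice of $w$.

Fix $0<\delta\leq1/2$ and put $r=\lceil\delta^{-\ell}\rceil$. Let $N=N_n$ with $n$ large, and define $Q$, $R$ and $M$ as above. For $g\in G^k$ and $y\in N$, the element
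$$w(yg_1,g_2,\dots,g_k)\,w(g)^{-1}$$
lies in $N$. Its image in $M$ is obtained by applying the Fox derivative $\partial w/\partial x_1$, evaluated at $g$, to the image of $y$. Explicitly, a letter $x_1$ in position $i$ contributes $u_{i-1}(g)$, and a letter $x_1^{-1}$ in position $i$ contributes $-u_i(g)$. As $w$ is reduced and ends in $x_1$, the sum of these contributions is $u_{\ell-1}(g)h(g)$, where
$$h(g)=1+\sum_{i=0}^{\ell-2}c_i\,s_i(g)\in R$$
and the integers $c_i$ depend only on $w$.

Let $D$ be the set of tuples $g$ such that $h(g)$ annihilates $M$. It is a union of cosets of $N\times\dots\times N$. If $g\notin D$, then the elements $y\in N$ with $w(yg_1,g_2,\dots,g_k)=a$ make up a proportion at most $1/p$ of $N$. So $E$ fills at most half of each coset outside $D$. Writing $E_N$ for the union of the cosets which meet $E$, we obtain
$$\mu(E\setminus D)\leq\mu(E_N\setminus E).$$
Since $E$ is closed and the subgroups $N_n$ have trivial intersection, the sets $E_{N_n}$ decrease to $E$. Hence $\mu(D)\geq\mu(E)/2$ for all large $n$.

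By \eqref{spread} and Lemma \ref{greedy}, for all large $n$ there are $g^{(1)},\dots,g^{(r)}\in D$ such that the sets
$$S_j=\{s_i(g^{(j)})N\mid0\leq i\leq\ell-2\}\subseteq Q$$
are pairwise disjoint and do not contain the identity. Put $h_j=h(g^{(j)})$ and define $W$ as in Lemma \ref{coh}. If $v\in W$ and $q\in Q$, the equation $vh_j=0$ expresses the coefficient of $q$ in $v$ as a linear combination of the coefficients of the elements of $qS_j^{-1}$. For each $q$ these $r$ sets are pairwise disjoint. By Lemma \ref{sample}, there is a set $\Delta\subseteq Q$ of size less than $2\delta|Q|$ such that an element of $W$ vanishing on $\Delta$ is zero. Thus $\dim W<2\delta|Q|$, and Lemma \ref{coh} gives
$$\frac{d_p(N_n)}{|G:N_n|}\leq2d\delta+\frac{r+1}{e_n},$$
where $e_n$ is the largest order of an element of $G/N_n$. As $G$ is infinite, $e_n\to\infty$ by Theorem \ref{rbp}. Since $\delta$ is arbitrary, the first assertion follows.

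Finally, let $G$ be a finitely generated pro-$p$ group of positive rank gradient. Then $G$ is infinite, it has a chain $(N_n)$ as in the statement, and $d_p(N_n)=d(N_n)$ is at least a fixed positive multiple of $|G:N_n|$. By the first assertion, $G$ is randomly free.
\end{proof}

\begin{cor}
Let $\Gamma$ be a finitely presented residually finite group with positive first $\ell^2$-Betti number. Then the profinite completion of $\Gamma$ is randomly free.
\end{cor}

\begin{proof}
Let $(\Gamma_n)$ be a chain of normal subgroups of finite index which is cofinal among the subgroups of finite index, and let $N_n$ be the closure of $\Gamma_n$ in the completion. By L\"uck's approximation theorem \cite{luck}, the ratios $b_1(\Gamma_n)/|\Gamma:\Gamma_n|$ converge to the first $\ell^2$-Betti number of $\Gamma$, where $b_1$ is the rank of the abelianization. In particular $\Gamma$ is infinite. Since $d_p(N_n)\geq b_1(\Gamma_n)$, Theorem \ref{gradient} applies.
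\end{proof}

\end{document}
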